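\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\Ball}{\mathbb B}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{d_{\mathrm{TV}}}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\title{Weak well-posedness and H\"older estimates for SDEs with large critical drifts driven by fractional Brownian motion}
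\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation $\mathrm dX_t=b(t,X_t)\dd t+\mathrm dB^H_t$ in $\R^d$ for every Hurst parameter $H\in(0,1)$. The drift belongs to the weak Lebesgue space $L^{q,\infty}_tL^{p,\infty}_x$ on the critical Ladyzhenskaya--Prodi--Serrin line $\frac1q+\frac{Hd}p=1-H$, and its norm may be arbitrarily large. For $q<\infty$ we prove weak existence, unconditional uniqueness in law, and a H\"older estimate of Krylov--Safonov type in total variation. At the endpoint $q=\infty$ we treat divergence-free drifts, under a local integrability condition which is automatic if $Hd>1$. There we prove weak well-posedness in a scale-invariant class of solutions, and a De Giorgi--Nash theorem: the density is H\"older continuous and satisfies upper and lower bounds that depend only on the critical norm. We also show that uniqueness in law fails beyond the critical line, and that strong solutions need not exist on it. The proofs extract from the noise independent components that act on disjoint time intervals. Conditionally on the remainder, the solution is a Markov chain.
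\end{abstract}

\tableofcontents

\section{Introduction}

Let $B=B^H$ be a $d$-dimensional fractional Brownian motion (fBm) with Hurst parameter $H\in(0,1)$. This paper concerns the stochastic differential equation (SDE)
\begin{equation}\label{sde}
\mathrm dX_t=b(t,X_t)\dd t+\mathrm dB_t,\qquad X_0=x\in\R^d,\quad t\in[0,1],
\end{equation}
with a Borel drift $b$. Rescaling time by $\tau$ and space by $\tau^H$ preserves the noise and multiplies the $L^q_tL^p_x$ norm of $b$ by $\tau^{1-H-1/q-Hd/p}$. The subcritical Ladyzhenskaya--Prodi--Serrin (LPS) condition asks that this exponent be positive, so that the drift is a small perturbation on small scales. We work instead under the critical relation
\begin{equation}\label{H1}\tag{H1}
\frac1q+\frac{Hd}p=1-H .
\end{equation}

The question is whether the noise still regularizes when the drift is large on every scale. Typical examples are singularities of size $M|t-t_0|^{H-1}$ and moving vortices of size $M|x-z_t|^{1-1/H}$, with $M$ large. For $H=1/2$, estimates without smallness come from the theories of De Giorgi--Nash and Krylov--Safonov. For $H\ne1/2$ there is no parabolic equation to which these theories could be applied. We prove their counterparts for \eqref{sde} and deduce well-posedness in law.

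\subsection{Main Results}

For $1<p\le\infty$ we norm the weak Lebesgue space by
\[
\|f\|_{L^{p,\infty}}:=\sup_{0<|E|<\infty}|E|^{\frac1p-1}\int_E|f| .
\]
For $1\le p\le\infty$, the same supremum taken over balls only is the Morrey norm $\|f\|_{\M^p}$. Thus $L^p\subset L^{p,\infty}\subset\M^p$ for $p>1$, while $\M^1=L^1$ and $\M^\infty=L^\infty$. In addition to \eqref{H1} we assume one of the following conditions.
\begin{itemize}
\item[(H2)] $q<\infty$, $1\le p\le\infty$, and $\beta(t):=\|b(t,\cdot)\|_{\M^p}$ belongs to $L^{q,\infty}(0,1)$.
\item[(H3)] $q=\infty$, $p>1$, $d\ge2$, $\beta(t):=\|b(t,\cdot)\|_{L^{p,\infty}}$ belongs to $L^\infty(0,1)$, $\dv b=0$, and $b\in L^{1/(1-H)}_{\rm loc}([0,1]\times\R^d)$.
\end{itemize}
In both cases we put $\|b\|:=\|\beta\|_{L^{q,\infty}}$. The last requirement in (H3) does not enter any estimate. It holds automatically when $Hd>1$, since then $p>1/(1-H)$.

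A drift is called \emph{regular} if it is smooth in $x$ and is bounded together with each of its spatial derivatives. We write $\cB_M$ for the set of regular drifts which satisfy the condition under consideration, (H2) or (H3), with $\|b\|\le M$.

\begin{theorem}\label{thm1}
Let $H\in(0,1)$. Assume \eqref{H1} and either {\rm(H2)} or {\rm(H3)}, and let $\|b\|\le M$, where $M<\infty$ is arbitrary.
\begin{enumerate}
\item[\rm(i)] For every $x\in\R^d$, equation \eqref{sde} has a weak solution $(X^x,B)$. Under {\rm(H3)} it satisfies
\begin{equation}\label{class}
\int_s^1|b(t,X_t)|^{\frac1{1-H}}\dd t<\infty\quad\text{a.s., for every }s>0 .
\end{equation}
\item[\rm(ii)] Under {\rm(H2)}, all weak solutions $(X,B)$ starting from $x$ have the same law. Under {\rm(H3)}, this holds for all weak solutions satisfying \eqref{class}.
\item[\rm(iii)] Let $b_n\in\cB_M$, $b_n\to b$ in $L^1_{\rm loc}$ and $x_n\to x$. If $X^n$ are the corresponding solutions, then $(X^n,B)\to(X^x,B)$ in law.
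\item[\rm(iv)] There are $\theta\in(0,1)$ and $C$, depending only on $H,d,p,M$, such that
\[
\TV\big(\Law(X^x|_{[t,1]}),\Law(X^y|_{[t,1]})\big)\le C\Big(\frac{|x-y|}{t^H}\Big)^\theta,\qquad x,y\in\R^d,\ t\in(0,1].
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm2}
Let $H\in(0,1)$, assume \eqref{H1} and {\rm(H3)}, and let $\|b\|\le M$. Put $\varkappa=\min\{2,1/(1-H)\}$. For $t\in(0,1]$, the variable $X^x_t$ has a density $\rho_t(x,\cdot)$, and
\begin{align*}
\rho_t(x,y)&\le Ct^{-Hd}\exp\big(-c\,(|x-y|/t^H)^\varkappa\big),\\
\rho_t(x,y)&\ge c_R\,t^{-Hd}\qquad\text{whenever }|x-y|\le Rt^H,\\
|\rho_t(x,y)-\rho_t(x',y')|&\le Ct^{-Hd}\Big(\frac{|x-x'|+|y-y'|}{t^H}\Big)^\theta .
\end{align*}
Here $R>0$ is arbitrary. The positive constants depend only on $H,d,M$, except that $c_R$ also depends on $R$.
\end{theorem}

By scaling, both theorems hold on any finite time interval with the same constants. The next result shows that neither the range of exponents nor the notion of solution can be improved.

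\begin{theorem}\label{thm3}
Let $H\in(0,1)$, $d\ge2$ and $x=0$.
\begin{enumerate}
\item[\rm(i)] Let $p,q\in[1,\infty]$ and $\frac1q+\frac{Hd}p>1-H$. For some divergence-free $b\in L^q_tL^p_x$, equation \eqref{sde} has two solutions which satisfy \eqref{class} and have mutually singular laws.
\item[\rm(ii)] For some divergence-free $b$, smooth in $x$ and satisfying $|b(t,x)|\le Ct^{H-1}\one_{\{|x|\le Ct^H\}}$, equation \eqref{sde} has no strong solution. This drift belongs to $L^{q,\infty}_tL^p_x$ for all $p,q$ satisfying \eqref{H1}.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:examples}
Since $q$ can be lowered on a bounded interval, (H2) covers every subcritical space $L^q_tL^p_x$. Uniqueness of the law of $(X,B)$ turns strong existence into pathwise uniqueness: if $(S(B),B)$ is a solution, then every solution satisfies $X=S(B)$. In particular, the strong solutions of Gu and Yu \cite{GY} are pathwise unique. For $d=3$ and $H=2/5$, condition (H3) holds for every incompressible velocity field with bounded kinetic energy.
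\end{remark}

\begin{remark}
Under (H3) we do not prove uniqueness outside the class \eqref{class}. The integral in \eqref{class} is scale invariant, and for $H=1/2$ it is the usual energy. Some structural condition is needed when $q=\infty$: for $H=1/2$ and large $M$, the drift $-Mx/|x|^2$ admits no weak solution starting at the origin \cite{BFGM}.
\end{remark}

\subsection{Motivation and Previous Results}

For Brownian noise, Krylov and R\"ockner \cite{KR} proved strong well-posedness under the subcritical LPS condition. R\"ockner and Zhao \cite{RZ} obtained weak well-posedness on the critical line, including the endpoint $q=\infty$ under a condition on $\dv b$. Critical Morrey drifts of small norm are treated in \cite{Kin,Kry}. For large coefficients, the basic estimates go back to Nash \cite{Nash}, Aronson \cite{Aro}, and Krylov and Safonov \cite{KS}. Osada \cite{Osa} and Caffarelli and Vasseur \cite{CV} proved estimates of this kind for critical incompressible drifts. All these arguments use the generator of a Markov process.

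Regularization by fBm was first proved by Nualart and Ouknine \cite{NO}. Much of the later theory rests on the sewing methods of Catellier and Gubinelli \cite{CG} and L\^e \cite{Le}. Our starting point is the work of Gu and Yu \cite{GY}. They construct strong solutions for $H<1/2$ throughout the subcritical region with $2\le p,q<\infty$, and they leave uniqueness open. Butkovsky, L\^e and Matsuda \cite{BLM} prove path-by-path uniqueness in a large part of the subcritical region. Uniqueness in law has been obtained by generalized couplings in \cite{BM,Lag,BLL}.

Table \ref{tab} lists what these works give for integrable drifts. The papers \cite{GG,BM,Lag} also cover distributional drifts, which we do not consider.

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.35}
\caption{Results for integrable drifts. Here LPS means $\frac1q+\frac{Hd}p<1-H$.}\label{tab}
\begin{tabular}{|l|l|p{5.1cm}|p{4.1cm}|}
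\hline
Reference & Hurst parameter & Drift & Conclusion\\ \hline
\cite{BG} & $(0,1)$ & $\frac{1-H}q+\frac{Hd}p<1-H$ & weak existence\\ \hline
\cite{GG} & $(0,\frac12)$ & $\frac1{\min\{q,2\}}+\frac{Hd}p<1-H$ & strong well-posedness\\ \hline
\cite{GY} & $(0,\frac12)$ & LPS, $2\le p,q<\infty$ & strong existence\\ \hline
\cite{BLM} & $(0,\frac12)$ & LPS, $p\ge2Hd$, and a further condition if $p\le\frac1{1-H}$ & strong well-posedness\\ \hline
\cite{BM,Lag} & $(0,\frac12]$ & LPS, $\frac{2Hd}p<1-H$ & conditional uniqueness in law\\ \hline
\cite{Lag} & $(\frac12,\frac34)$ & autonomous, $\frac{Hd}p<\frac34-H$ & conditional uniqueness in law\\ \hline
\cite{BLL} & $(\frac12,\frac{1+\sqrt5}4)$ & autonomous, bounded & weak well-posedness\\ \hline
This paper & $(0,1)$ & critical, of any size, (H2) or (H3) & weak well-posedness (conditional if $q=\infty$)\\ \hline
\end{tabular}
\end{table}

Gaussian density bounds for subcritical drifts are proved in \cite{AGRT}. Hess-Childs and Rowan \cite{HCR} construct drifts for which pathwise uniqueness fails, and Galeati and Gerencs\'er \cite{GG} give supercritical examples of non-uniqueness in law. Theorem \ref{thm3}(i) is an incompressible version of the latter. We know of no earlier uniqueness theorem or H\"older estimate for large critical drifts when $H\neq1/2$.

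\medskip\noindent\textbf{Main contributions and proof strategy.}
The argument has three parts.

First, we replace the Markov property by a decomposition of the noise. On a lacunary family of intervals, $B$ is the sum of independent small multiples of fBm, one on each interval, and an independent remainder (Lemma \ref{lem:split}). Conditioning on the remainder only translates the drift in space, which preserves our assumptions. The H\"older estimate then follows from two bounds at unit scale, by a contraction argument of Harris type as in Hairer and Mattingly \cite{HM}.

Second, we prove these two bounds without smallness. For $q<\infty$ we use a nonlinear maximal inequality for $t\mapsto\E|b(t,X_t)|$. It is related to the sublinear Krylov estimate of Butkovsky and Gallay \cite{BG}, and we derive it by the freezing method of Fournier--Printems \cite{FP} and Romito \cite{Rom}. For $q=\infty$ we need a Nash bound, although for $H>1/2$ we have no energy identity. We show that a fixed amount of $L^2$ norm is converted into variance in each unit of time. A lower bound then comes from a discrete expansion of positivity, in the spirit of De Giorgi's isoperimetric argument.

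Third, we compare an arbitrary weak solution with the flow of a truncated drift. For $q<\infty$, scaling alone leaves an error that does not tend to zero. The H\"older estimate improves the gradient bound by a small power of the truncation scale, and this makes the error vanish.

Section \ref{sec2} contains the decompositions of the noise. Section \ref{sec3} states the two bounds and derives their consequences. Sections \ref{sec4} and \ref{sec5} prove them under (H2) and (H3), respectively, and Section \ref{sec6} proves Theorems \ref{thm1} and \ref{thm2}. Appendix \ref{appA} contains technical lemmas, and Appendix \ref{appB} proves Theorem \ref{thm3}.

\subsection{Notation, Conventions and Definitions}

\begin{itemize}
\item Unless stated otherwise, constants $C,c>0$ depend only on $H,d,p,M$ and on auxiliary exponents fixed in the argument. The exponent conjugate to $r$ is $r'$.
\item We write $w_{s,t}=w_t-w_s$. The future increments of the noise are $\Theta_t=(B_{t,r})_{r\in[t,1]}$.
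\item $\Ball_R$ is the centered ball of radius $R$, and $\Gamma_\ell$ is the density of $N(0,\ell^2I_d)$. We put $\TV(\mu,\nu)=\sup_E|\mu(E)-\nu(E)|$.
\item $\alpha^*$ is the uncentered Hardy--Littlewood maximal function of $\alpha\one_{[0,1]}$, and $\|\cdot\|_r$ is the $L^r$ norm.
\item $(\Delta_j)_{j\ge-1}$ are the Littlewood--Paley blocks on $\R^d$, and $S_J=\sum_{j\le J}\Delta_j$. We use Bernstein's inequalities and the bound $\|\Delta_j\Gamma_\ell\|_1\le Ce^{-c4^j\ell^2}$ for $j\ge0$; see \cite[Chapter 2]{BCD}. The symbol $o_j$ denotes any sequence that decays faster than every power of $2^{-j}$. Thus $\|\Delta_j\Gamma_{c2^{-aj}}\|_1\le o_j$ for fixed $a<1$.
\end{itemize}

\begin{definition}
A \emph{weak solution} of \eqref{sde} is a pair $(X,B)$ on a filtered probability space satisfying the usual conditions, with the following properties. The noise has the standard Volterra representation $B_t=\int_0^tK_H(t,s)\dd W_s$, where $W$ is an $(\F_t)$-Brownian motion \cite{NO}. The process $X$ is continuous and adapted, $\int_0^1|b(t,X_t)|\dd t<\infty$ a.s., and \eqref{sde} holds in integral form. The solution is \emph{strong} if $X$ is adapted to the completed filtration of $B$.
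\end{definition}

Since $B$ and $W$ generate the same filtration, $\F_s$ and $B$ are conditionally independent given $B|_{[0,s]}$. We write $\E_s=\E[\,\cdot\,|\F_s]$. For functionals of $B$ we always compute $\E_s$ with a regular conditional law of $B$ given $B|_{[0,s]}$.

\section{Preliminaries}\label{sec2}

\subsection{Independent Components of the Noise}

In this subsection all processes are continuous, centered and Gaussian. They start from zero and have i.i.d.\ coordinates. We write $Y\succeq Y^1\oplus\dots\oplus Y^n$ if $Y$ has the law of $Z+Y^1+\dots+Y^n$ for some process $Z$, with all summands independent. This relation is transitive. It holds as soon as, for one coordinate and every step function $\phi$,
\[
\sum_k\Var\int\phi\dd Y^k\le\Var\int\phi\dd Y .
\]
Indeed, the difference of the covariances is then the covariance of a process $Z$. Its increments have no larger variance than those of $Y$, so it has a continuous version for the processes used below.

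For $I=[s,t]$, let $B^I$ be a process which vanishes before $s$, runs as an fBm on $I$, and is constant after $t$.

\begin{lemma}\label{lem:split}
There is $\sigma=\sigma(H)\in(0,1]$ with the following property. Let $I_1,\dots,I_n\subset[0,1]$ be intervals with disjoint interiors. Suppose that some point $s$ satisfies $\operatorname{dist}(s,I_k)\le|I_k|$ for all $k$. Then
\[
B\succeq\sigma B^{I_1}\oplus\dots\oplus\sigma B^{I_n}.
\]
\end{lemma}

\begin{proof}
The case $H=1/2$ is clear. Otherwise put $a=|H-1/2|\in(0,1/2)$ and
\[
[\psi]_I^2=\iint_{I\times I}\frac{|\psi(u)-\psi(v)|^2}{|u-v|^{1+2a}}\dd u\dd v,\qquad[\psi]=[\psi]_\R .
\]
We use two standard inequalities:
\begin{equation}\label{hardy}
[\psi\one_I]^2\le C[\psi]_I^2+C|I|^{-2a}\int_I\psi^2,\qquad\int_\R|u-s|^{-2a}\psi(u)^2\dd u\le C[\psi]^2 .
\end{equation}
The first is the rescaled form of the boundedness of extension by zero on $W^{a,2}(0,1)$ \cite[Chapter 1, Section 11]{LM}. The second is the fractional Hardy inequality \cite[Chapter 2]{BCD}. Since $|u-s|\le2|I_k|$ on $I_k$, they give
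\begin{equation}\label{lac}
\sum_k[\psi\one_{I_k}]^2\le C[\psi]^2 .
\end{equation}

Recall that $\nu(\phi):=\Var\int\phi\dd B=c_H\int_\R|\hat\phi(u)|^2|u|^{1-2H}\dd u$. We must show that $\sum_k\nu(\phi\one_{I_k})\le C\nu(\phi)$. For $H<1/2$ we have $\nu(\phi)=c[\phi]^2$, so this is \eqref{lac}.

For $H>1/2$, the norm $\nu^{1/2}$ is a multiple of the dual norm of $[\,\cdot\,]$. If functions $g_k$ have disjoint supports, then at most two of the differences $g_k(u)-g_k(v)$ are nonzero. Together with \eqref{lac} for a single interval, this gives
\[
\Big[\sum_k\psi_k\one_{I_k}\Big]^2\le2\sum_k[\psi_k\one_{I_k}]^2\le C\sum_k[\psi_k]^2 .
\]
Hence $\sum_k\int\phi\one_{I_k}\psi_k\le C\nu(\phi)^{1/2}(\sum_k[\psi_k]^2)^{1/2}$. Taking the supremum over $(\psi_k)$ finishes the proof.
\end{proof}

The lemma applies in particular to one interval and to two adjacent intervals. Each application costs a factor $\sigma$. In Section \ref{sec5} we need a component that can be subdivided indefinitely without loss.

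\begin{lemma}\label{lem:xi}
Let $h=\max\{H,1/2\}$. After decreasing $\sigma$, there are processes $\xi^I$, indexed by compact intervals $I\subset\R_+$, with the following properties.
\begin{enumerate}
\item[\rm(a)] $\xi^I$ vanishes before $I$ and is constant after $I$. Its total increment has density $\Gamma_{\sigma|I|^h}$, and the law of its increments is invariant under reflection of $I$.
\item[\rm(b)] $(\xi^{[s,s+\tau]}_{s+\tau r})_{r\in[0,1]}$ has the law of $\tau^h\xi^{[0,1]}$.
\item[\rm(c)] $\xi^I\succeq\xi^{J_1}\oplus\dots\oplus\xi^{J_n}$ for all subintervals $J_k\subset I$ with disjoint interiors.
\item[\rm(d)] $B\succeq\xi^{[0,1]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $H\le1/2$, let $\xi^I$ be $\sigma$ times a Brownian motion run on $I$. Only (d) needs proof. It is trivial for $H=1/2$, and for $H<1/2$ it follows from Hardy's inequality in \eqref{hardy} with $s=0$.

For $H>1/2$ we use the representation of fBm by random intervals; see Kaj and Taqqu \cite{KT}. Let $\mathcal W$ be an $\R^d$-valued white noise on $\{(u,v)\in\R^2:u<v\}$, and consider
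\[
\int\big|[0,t]\cap[u,v]\big|\,(v-u)^{H-2}\,\mathcal W(\mathrm du,\mathrm dv).
\]
The integrand is square integrable because $1/2<H<1$. The process has stationary increments and is $H$-self-similar, so it is a multiple of fBm. Define $\xi^I$ by restricting the integral to $\{[u,v]\subset I\}$ and multiplying by a small constant. Properties (a) and (b) follow by changes of variables. Properties (c) and (d) hold because the restrictions of $\mathcal W$ to disjoint sets are independent.
\end{proof}

\subsection{Conditioning on the Remainder}\label{sec:cond}

For a regular drift $b$ and a continuous path $w$, let $\Phi^{b,w}_{s,t}$ be the flow of $\mathrm dX=b(t,X)\dd t+\mathrm dw$. It depends on $w$ only through its increments on $[s,t]$. We omit $w$ when $w=B$, and we omit $b$ when it is clear. Put $P^b\phi(x)=\E\phi(\Phi^b_{0,1}(x))$. For a continuous path $z$ and $b^z(t,x):=b(t,x+z_t)$,
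\begin{equation}\label{gal}
\Phi^{b,z+w}_{s,t}(x)=\Phi^{b^z,w}_{s,t}(x-z_s)+z_t .
\end{equation}
The class $\cB_M$ is invariant under $b\mapsto b^z$, under time reversal $b\mapsto-b(1-\cdot,\cdot)$, and under the scaling $b\mapsto\tau^{1-H}b(s+\tau\,\cdot,\tau^H\cdot)$.

To \emph{split along} intervals $I_1,\dots,I_n$ means to write $B=Z+\sum_k\sigma B^{I_k}$ as in Lemma \ref{lem:split}, and to condition on $Z$. The flows over the $I_k$ are then independent, and the flows over the remaining intervals are deterministic. Let $I=[s,s+\tau]$ be one of the $I_k$, and put $\ell=\sigma\tau^H$. By \eqref{gal}, the conditional law of $(\Phi_{s,s+\tau r}(x))_{r\in[0,1]}$ is that of
\begin{equation}\label{block}
Z_{s+\tau r}+\ell\,\Phi^{\tilde b}_{0,r}\Big(\frac{x-Z_s}\ell\Big),\qquad
\tilde b(r,y):=\frac\tau\ell\,b(s+\tau r,Z_{s+\tau r}+\ell y).
\end{equation}
Here $Z$ is frozen and $\Phi^{\tilde b}$ is driven by an fBm. By \eqref{H1}, the spatial norm of $\tilde b$ is
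\begin{equation}\label{blocknorm}
\tilde\beta(r)=\sigma^{-1-d/p}\tau^{1/q}\beta(s+\tau r).
\end{equation}
Hence $\tilde b\in\cB_{M'}$ with $M'=\sigma^{-1-d/p}M$, for every value of $Z$.

If all $I_k$ lie in $[s,t]$, then $B|_{[0,s]}$ and $\Theta_t$ are functions of $Z$. A deterministic bound that holds conditionally on $Z$ therefore also holds conditionally on $\F_s$.

\subsection{Density Estimate}

The next lemma applies to an arbitrary adapted perturbation of the noise.

\begin{lemma}\label{lem:freeze}
Let $Y=x+A+B$, where $A$ is adapted and absolutely continuous. Let $\mu_t$ be the law of $Y_t$, and let $\mu^\Theta_t$ be its conditional law given $\Theta_t$. Fix $\bar H\in(H,1)$ and put $\eps_j=2^{-j/\bar H}$. If $j\ge0$ and $\eps_j\le t$, then
\begin{equation}\label{freeze1}
\|\Delta_j\mu_t\|_1\le\E\|\Delta_j\mu_t^\Theta\|_1\le o_j+C2^j\,\E|A_{t-\eps_j,t}| .
\end{equation}
Consequently, with $\alpha(t)=\E|\dot A_t|$ and $a(t)=t^{\bar H-1}+\alpha^*(t)$,
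\begin{equation}\label{freeze2}
\|\Delta_j\mu_t\|_1\le\E\|\Delta_j\mu_t^\Theta\|_1\le C\min\big\{1,\ a(t)2^{-j(1/\bar H-1)}\big\},\qquad j\ge-1 .
\end{equation}
\end{lemma}

\begin{proof}
The first inequality in each line is convexity. Let $\eps=\eps_j$. The conditional law of $B_t$ given $\F_{t-\eps}$ and $\Theta_t$ equals its conditional law given $B|_{[0,t-\eps]}$ and $\Theta_t$. Splitting along $[t-\eps,t]$ shows that this law is the convolution of $\Gamma_{\sigma\eps^H}$ with a probability measure. The same is then true of the conditional law of $Y_t-A_{t-\eps,t}$ given $\Theta_t$. The $j$th block of that law has $L^1$ norm at most $o_j$. Since $\|\Delta_j(\delta_y-\delta_{y'})\|_1\le C2^j|y-y'|$, we obtain \eqref{freeze1}.

Estimate \eqref{freeze2} is trivial when the minimum equals $1$. Otherwise $\eps_j^{\bar H-1}>a(t)\ge t^{\bar H-1}$, so $\eps_j<t$. It remains to use $\E|A_{t-\eps_j,t}|\le\eps_j\alpha^*(t)$ and $a(t)\ge1$.
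\end{proof}

\section{Scheme of the Proof}\label{sec3}

Under either (H2) or (H3), we will prove the following two estimates for \emph{every} finite $M$ and all $b\in\cB_M$. The first bounds the displacement caused by the drift:
\begin{equation}\label{E1}\tag{E1}
\sup_x\E\int_0^1|b(t,\Phi_{0,t}(x))|\dd t\le C(M).
\end{equation}
The second says that transition laws overlap: for each $R$ there is $\eps(M,R)>0$ such that
\begin{equation}\label{E2}\tag{E2}
\TV\big(P^b(x,\cdot),P^b(y,\cdot)\big)\le1-\eps(M,R)\qquad\text{if }|x-y|\le R .
\end{equation}
In this section we derive their consequences, and we prove the comparison lemma used for uniqueness.

\begin{lemma}\label{lem:mom}
Suppose that \eqref{E1} holds for every $M$. Let $b\in\cB_M$, $s_0\le s<t$, and $X_r=\Phi_{s_0,r}(X_{s_0})$, where $X_{s_0}$ is $\F_{s_0}$-measurable. Then
\begin{equation}\label{mom}
\E_s\Big(\int_s^t|b(r,X_r)|\dd r\Big)^m\le m!\,\big(C(t-s)^H\big)^m,\qquad m\in\mathbb N .
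\end{equation}
Moreover, $\PP(\sup_r|X_r-X_{s_0}|>R)\le C\exp(-cR^\varkappa)$.
\end{lemma}

\begin{proof}
For $m=1$, split along $[s,t]$ and apply \eqref{E1} to the drift in \eqref{block}. For general $m$, write the power as $m!$ times an integral over a simplex and condition successively.

By \eqref{mom}, on an interval of length $1/n$ the conditional expectation of $\exp(cn^H\int|b(r,X_r)|\dd r)$ is at most $2$. Hence
\[
\PP\Big(\int_{s_0}^1|b(r,X_r)|\dd r>R\Big)\le2^ne^{-cn^HR}.
\]
Take $n$ close to a small multiple of $R^{1/(1-H)}$, and use the Gaussian tail of $\sup|B|$.
\end{proof}

\begin{proposition}\label{prop:holder}
Suppose that \eqref{E1} and \eqref{E2} hold for every $M$. There is $\theta=\theta(M)\in(0,1)$ with the following property. For $b\in\cB_M$ and $s<t$, almost surely, for all Borel $G$ with $|G|\le1$, the function $u(x)=\E_sG(\Phi_{s,t}(x),\Theta_t)$ satisfies
\[
|u(x)-u(y)|\le C\Big(\frac{|x-y|}{(t-s)^H}\Big)^\theta,\qquad x,y\in\R^d .
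\]
\end{proposition}

\begin{proof}
Let $n\ge1$ and $\tau=(t-s)/(2^n-1)$. Split along
\[
I_k=\big[s+(2^k-1)\tau,\ s+(2^{k+1}-1)\tau\big],\qquad0\le k<n .
\]
These intervals satisfy the hypothesis of Lemma \ref{lem:split}. Let $P_k$ be the conditional transition kernel over $I_k$, and put $\ell_k=\sigma(2^k\tau)^H$.

Fix $x\ne y$ and put $v=|x-y|/\ell_k$. Let $(X,Y)$ be a maximal coupling of $P_k(x,\cdot)$ and $P_k(y,\cdot)$. By \eqref{block} and \eqref{E1},
\[
\E|X-Y|/\ell_{k+1}\le2^{-H}v+C_1 .
\]
Put $R=2C_1/(1-2^{-H})$. By \eqref{E2}, we have $\PP(X\ne Y)\le1-\eps$ when $v\le R$, where $\eps=\eps(M',R)$. Define
\[
d_k(x,y)=\one_{\{x\ne y\}}\big(1+\varsigma|x-y|/\ell_k\big),\qquad\varsigma=\frac\eps{2C_1}.
\]
Then
\[
\E\,d_{k+1}(X,Y)\le
\begin{cases}
1-\eps/2+2^{-H}\varsigma v,&v\le R,\\
1+\frac12(1+2^{-H})\varsigma v,&v>R.
\end{cases}
\]
In both cases the right side is at most $\lambda\,d_k(x,y)$, for some $\lambda<1$ independent of $k$, $n$ and $Z$.

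Given $Z$, the function $\phi=G(\cdot,\Theta_t)$ is fixed, and $|\phi(x)-\phi(y)|\le2d_n(x,y)$. Apply $P_{n-1},\dots,P_0$ in turn and then average over $Z$. This gives $|u(x)-u(y)|\le2\lambda^nd_0(x,y)$. We may assume $|x-y|\le(t-s)^H$. Choose the largest $n$ for which $\tau^H\ge|x-y|$. Then $d_0(x,y)\le C$ and $2^{-nH}\le C|x-y|(t-s)^{-H}$, which proves the claim.
\end{proof}

\begin{definition}
Let $g$ be a regular drift. A Borel function $\omega:(0,1]\to[1,\infty)$ is a \emph{gradient bound} for $g$ if, for all $r<t$, almost surely, all the functions
\[
y\mapsto\E_rG(\Phi^g_{r,t}(y),\Theta_t),\qquad G\text{ Borel},\ |G|\le1,
\]
are Lipschitz with constant $\omega(t-r)$. A \emph{test functional} is a map $F(Y)=f(Y_{t_1},\dots,Y_{t_m})$, where $0<t_1<\dots<t_m\le1$, $f\in C_b^1$ and $|f|\le1$.
\end{definition}

\begin{lemma}\label{lem:comp}
Let $\omega$ be a gradient bound for $g$, let $F$ be a test functional, and let $0\le s<t_1$. Suppose that $Y_t=Y_s+A_{s,t}+B_{s,t}$, $t\ge s$, is adapted and that $A$ is absolutely continuous. Put
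\[
\mathcal D(Y)=\sum_{j=1}^m\int_s^{t_j}\omega(t_j-r)\,|\dot A_r-g(r,Y_r)|\dd r .
\]
Then, for every $\eps>0$,
\[
\big|\E F(Y)-\E F(\Phi^g_{s,\cdot}(Y_s))\big|\le\eps+2\PP(\mathcal D(Y)\ge\eps).
\]
\end{lemma}

\begin{proof}
Let $t(r)$ be the first $t_j$ larger than $r$. Let $F_r(y)$ be the value of $f$ at the points $Y_{t_j}$ for $t_j\le r$ and $\Phi^g_{r,t_j}(y)$ for $t_j>r$. The Alekseev--Gr\"obner formula, applied to the ordinary differential equation for $Y-B$, gives
\[
F_u(Y_u)-F_s(Y_s)=\int_s^u\nabla F_r(Y_r)\cdot\big(\dot A_r-g(r,Y_r)\big)\dd r,\qquad s\le u\le t_m .
\]
The gradient $\nabla F_r$ is bounded by a deterministic constant, since $g$ is regular. Apart from $\F_r$-measurable parameters, $F_r(y)$ is a function of $\Phi^g_{r,t(r)}(y)$ and $\Theta_{t(r)}$. Hence $|\E_r\nabla F_r(Y_r)|\le\omega(t(r)-r)$.

Let $\zeta$ be the first time $u$ at which $\int_s^u\omega(t(r)-r)|\dot A_r-g(r,Y_r)|\dd r$ reaches $\eps$, with $\zeta=t_m$ if there is no such time. Take $u=\zeta$ above and condition on $\F_r$ inside the integral. Fubini's theorem applies because $\omega\ge1$. We obtain $|\E F_\zeta(Y_\zeta)-\E F_s(Y_s)|\le\eps$. Finally, $F_\zeta(Y_\zeta)=F(Y)$ on $\{\mathcal D(Y)<\eps\}$.
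\end{proof}

\section{Uniform Estimates for Finite Time Exponent}\label{sec4}

Throughout this section we assume \eqref{H1} and (H2).

\subsection{A Krylov Estimate for Arbitrary Weak Solutions}

\begin{proposition}\label{prop:krylov}
Let $1<\gamma<1/(1-H)$. There are $q_1\in(1,q)$ and $\kappa>0$, independent of $M$, with the following property. If $\|b\|\le M$ and $X$ is any weak solution of \eqref{sde}, then $\alpha(t)=\E|b(t,X_t)|$ and $\mu_t=\Law(X_t)$ satisfy
\begin{gather}
\|\alpha\|_\gamma\le C\|\beta\|_{q_1},\label{kry1}\\
\Big\|\sup_j2^{j(d/p+\kappa)}\|\Delta_j\mu_t\|_1\Big\|_{L^{q_1'}(\mathrm dt)}\le C .\label{kry2}
\end{gather}
In particular, \eqref{E1} holds.
\end{proposition}

\begin{proof}
Put $\lambda_0=Hd/(p(1-H))$. By \eqref{H1}, $1-\lambda_0=1/(q(1-H))$. We can therefore choose $\lambda\in(\lambda_0,1)$, and then $\bar H\in(H,1)$, such that
\[
q_1:=\frac\gamma{1-\lambda}<q,\qquad\kappa:=\lambda\Big(\frac1{\bar H}-1\Big)-\frac dp>0 .
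\]

Let $\zeta_n$ be the first time at which $\int_0^t|b(r,X_r)|\dd r$ reaches $n$. Set
\[
Y^n_t=x+\int_0^{t\wedge\zeta_n}b(r,X_r)\dd r+B_t,\qquad\alpha_n(t)=\E\big[|b(t,X_t)|\one_{\{t<\zeta_n\}}\big],
\]
and $a_n(t)=t^{\bar H-1}+\alpha_n^*(t)$. Then $\alpha_n\in L^1$ and $\alpha_n(t)\le\E|b(t,Y^n_t)|$. By \eqref{freeze2} and the inequality $\min\{1,u\}\le u^\lambda$,
\begin{equation}\label{kry3}
\|\Delta_j\Law(Y^n_t)\|_1\le Ca_n(t)^\lambda2^{-j(d/p+\kappa)} .
\end{equation}
Lemma \ref{lem:pair}(a) now gives
\begin{equation}\label{nonlin}
\alpha_n(t)\le C\beta(t)\big(t^{\bar H-1}+\alpha_n^*(t)\big)^\lambda\qquad\text{for a.e. }t .
\end{equation}

We first check that $\alpha_n\in L^\gamma$. Note that $t^{\bar H-1}\in L^\gamma$. Suppose that $\alpha_n\in L^{\gamma_0}$ with $1\le\gamma_0\le\gamma$. The weak-type maximal inequality and \eqref{nonlin} show that $\alpha_n\in L^{\gamma_1}$ whenever $1/\gamma_1>1/q+\lambda/\gamma_0$. The map $u\mapsto1/q+\lambda u$ is a contraction with fixed point $1/(q(1-\lambda))<1/\gamma$. So we reach $L^\gamma$ from $\gamma_0=1$ in finitely many steps.

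Since $1/\gamma=1/q_1+\lambda/\gamma$, H\"older's inequality and the strong maximal inequality yield
\[
\|\alpha_n\|_\gamma\le C\|\beta\|_{q_1}(1+\|\alpha_n\|_\gamma)^\lambda .
\]
Here $\lambda<1$ and $\|\beta\|_{q_1}\le CM$. Thus $\|\alpha_n\|_\gamma$ is bounded uniformly in $n$, and then $\|\alpha_n\|_\gamma\le C\|\beta\|_{q_1}$. Monotone convergence gives \eqref{kry1}.

Estimate \eqref{kry3} also holds for $X$, with $a(t)=t^{\bar H-1}+\alpha^*(t)$ in place of $a_n$. This implies \eqref{kry2}, because $\|a\|_\gamma\le C$ and $\gamma/\lambda>q_1'$.
\end{proof}

\subsection{Overlap of Transition Laws}

\begin{proposition}\label{prop:overlap}
Estimate \eqref{E2} holds for every $M$.
\end{proposition}

\begin{proof}
Fix $\gamma$ and $q_1$ as in Proposition \ref{prop:krylov}. By the weak-type maximal inequality, there is $t\in[1/2,1]$ with $(\beta^{q_1})^*(t)\le C$. Split along $[t-\tau,t]$, where $\tau\le1/2$ will be chosen below. Let $\tilde b$ be the drift in \eqref{block}.

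Let $z$ be any continuous path, and put $\tilde X_r=\Phi^{\tilde b^z}_{0,r}(y)$. Split the noise of $\tilde X$ along $[1-\eps,1]$. By \eqref{blocknorm} and the choice of $t$, the spatial norm of the resulting drift has $L^{q_1}(0,1)$ norm at most $C(\tau\eps)^{1/q}$. Hence \eqref{kry1} gives
\begin{equation}\label{small}
\E\int_{1-\eps}^1|\tilde b^z(r,\tilde X_r)|\dd r\le C\tau^{1/q}\eps^{H+1/q},\qquad0<\eps\le1 .
\end{equation}
Choose $\bar H\in(H,H+1/q)$. For blocks $j\le J$, use \eqref{small} with $\eps=1$ to compare $\tilde X_1$ with $y+B_1$. For $j>J$, use \eqref{freeze1} and \eqref{small}. This gives
\[
\|\Law(\tilde X_1)-\Gamma_1(\cdot-y)\|_1\le C2^J\tau^{1/q}+C2^{-J((H+1/q)/\bar H-1)} .
\]
Fix $J$ and then $\tau$, independently of $b\in\cB_M$, so that the right side is at most $1/4$.

Now let $|y-y'|\le R'$. Take for $z$ the Cameron--Martin path of least norm with $z_1=y-y'$. Its norm is $|y-y'|$. By \eqref{gal} and the preceding estimate, the laws of $\Phi^{\tilde b,B}_{0,1}(y)$ and $\Phi^{\tilde b,B+z}_{0,1}(y')$ are both within $1/4$ of $N(y,I_d)$. If a set $E$ has $N(y,I_d)$-measure at least $1/2$, it follows that $P^{\tilde b}(y,E)\ge1/4$. The Cameron--Martin formula and the Cauchy--Schwarz inequality also give
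\[
\tfrac14\le\PP\big(\Phi^{\tilde b,B+z}_{0,1}(y')\in E\big)\le e^{R'^2/2}P^{\tilde b}(y',E)^{1/2}.
\]
Every Borel set or its complement is such an $E$. Therefore
\[
\TV\big(P^{\tilde b}(y,\cdot),P^{\tilde b}(y',\cdot)\big)\le1-e^{-R'^2}/16 .
\]

Return to two initial points at distance at most $R$. The maps $\Phi_{0,t-\tau}$ and $\Phi_{t,1}$ are functions of $Z$. By \eqref{E1}, with probability at least $1/2$ the two solutions are within $2(R+2C)$ of each other at time $t-\tau$. On this event we apply the last estimate with $R'=2(R+2C)/(\sigma\tau^H)$. Applying the common map $\Phi_{t,1}$ does not increase the distance $\TV$. Averaging over $Z$ proves \eqref{E2}.
\end{proof}

\subsection{Gradient Bounds for Truncated Drifts}

Proposition \ref{prop:holder} is now available under (H2). We use it twice in the next proof: to start a regularity iteration, and to gain the factor $\tau^\eta$.

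\begin{proposition}\label{prop:grad}
Let $K\ge1$ and $\tau=K^{-q}$. Let $g\in\cB_M$ satisfy $\sup_t\|g(t,\cdot)\|_{\M^p}\le K$. Then each of the following is a gradient bound for $g$:
\begin{enumerate}
\item[\rm(i)] $\omega(u)=C_0(\tau^{-H}+u^{-H})$, where $C_0$ depends only on $H,d,p$;
\item[\rm(ii)] $\omega(u)=C\tau^{\eta-H}u^{-H}$, where $C$ and $\eta\in(0,H)$ depend only on $H,d,p,M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call $a>0$ \emph{admissible} if, for every $K\ge1$, there is $C(K)$ such that
\[
\|\Delta_jP^g\phi\|_\infty\le C(K)2^{-aj}
\]
for all $j$, all $|\phi|\le1$, and all regular $g$ with $\sup_t\|g(t,\cdot)\|_{\M^p}\le K$. For such $g$ we have $g\one_{[0,\tau]}\in\cB_1$. Apply Proposition \ref{prop:holder} on $[0,\tau]$ with $G(y,\Theta_\tau)=\phi(\Phi^g_{\tau,1}(y))$. It shows that $\theta(1)$ is admissible.

Suppose that $a<1$ is admissible. Split along $[0,\eps]$ and $[\eps,1]$, where $\eps\le1/2$. Given $Z$, the kernel over $[\eps,1]$ maps $\phi$ to a function $\psi$ with $\|\psi\|_{C^a}\le C(K)$, by \eqref{block} and \eqref{blocknorm}. By \eqref{kry1}, the conditional mean of $\int_0^\eps|g(r,\Phi_{0,r}(x))|\dd r$ is at most $C(K)\eps^{H+1/q}$. Removing the drift on $[0,\eps]$ therefore gives
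\[
\big\|P^g\phi-\Gamma_{\sigma\eps^H}*\E\psi(\cdot+Z_\eps)\big\|_\infty\le C(K)\eps^{(H+1/q)a}.
\]
Fix $\bar H\in(H,H+1/q)$, apply $\Delta_j$, and take $\eps=2^{-j/\bar H}$ for $j\geq1$. We find that $a(H+1/q)/\bar H$ is admissible. Smaller exponents remain admissible. After finitely many steps, $1+\delta$ is therefore admissible for some $\delta\in(0,1)$.

Let $u(y)=\E_rG(\Phi^g_{r,t}(y),\Theta_t)$ and $\tau_1=\min\{\tau,t-r\}$. Split along $[r,r+\tau_1]$. By \eqref{blocknorm}, the rescaled drift has spatial norm at most $\sigma^{-1-d/p}$ at all times. Hence $\tilde u(y)=u(\sigma\tau_1^Hy)$ is bounded in $C^{1+\delta}$ by a constant depending only on $H,d,p$. This proves (i).

By Proposition \ref{prop:holder}, the $\theta$-H\"older seminorm of $\tilde u$ is at most $C(\tau_1/(t-r))^{H\theta}$, where $\theta=\theta(M)$. Comparing $\nabla\tilde u$ with difference quotients of step $l>0$, we get
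\[
\|\nabla\tilde u\|_\infty\le C\big(\tau_1/(t-r)\big)^{H\theta}l^{\theta-1}+Cl^\delta .
\]
Optimize in $l$. With $\eta=H\theta\delta/(1+\delta-\theta)<H$, this gives
\[
\|\nabla u\|_\infty\le C\tau_1^{\eta-H}(t-r)^{-\eta}\le C\tau^{\eta-H}(t-r)^{-H},
\]
which is (ii).
\end{proof}

\section{Uniform Estimates at the Divergence-Free Endpoint}\label{sec5}

In this section we assume \eqref{H1} and (H3), so that $p=Hd/(1-H)$. Drifts in $\cB_M$ may now be defined for all $t\ge0$. Recall that $h=\max\{H,1/2\}$.

A \emph{local kernel of length $\tau$} is an operator
\[
Q\phi(x)=\E\phi\big(\Phi^{b,\xi^I}_{s,t}(x)\big),\qquad I=[s,t],\quad t-s=\tau,\quad b\in\cB_M .
\]
The flow preserves volume, so $Q$ is a contraction on every $L^r$. The inverse flow is the flow of the time-reversed equation. By Lemma \ref{lem:xi}(a), the adjoint of $Q$ is therefore a local kernel of the same length. In the same way, the adjoint of $P^b$ is $P^{\check b}$, where $\check b=-b(1-\cdot,\cdot)$.

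Divide $I$ into $n$ consecutive intervals. Lemma \ref{lem:xi}(c) and \eqref{gal} give
\begin{equation}\label{mix}
Q\phi=\E\big[Q_1\cdots Q_n\big(\phi(\cdot+Z_t)\big)\big],
\end{equation}
where $Z$ is the remainder and the $Q_k$ are the local kernels of $b^Z$ on these intervals. By Lemma \ref{lem:xi}(d), $P^b$ has a representation of the same form with $I=[0,1]$.

\begin{lemma}\label{lem:duh}
Let $Q$ be a local kernel of length $\tau$, let $|\phi|\le1$, and let $0<\eps\le\tau$. Then
\[
Q\phi=\Gamma_{\sigma\eps^h}*v_\eps+\dv V_\eps ,
\]
where $v_\tau=\phi$ and
\[
\|v_\eps\|_\infty\le1,\quad\|v_\eps\|_1\le\|\phi\|_1,\quad\|V_\eps\|_{L^{p,\infty}}\le M\eps,\quad\|V_\eps\|_1\le M\eps\|\phi\|_1^{1/p'} .
\]
\end{lemma}

\begin{proof}
Put $w=\xi^I$ and $U_r=\phi\circ\Phi^{b,w}_{r,t}$. The function $U_r(\cdot+w_r)$ solves the backward transport equation with drift $b^w$. Since $\dv b=0$, we have, in the sense of distributions,
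\begin{equation}\label{path}
U_s=U_{s+\eps}(\cdot+w_{s,s+\eps})+\dv\int_s^{s+\eps}\big(b(r,\cdot)U_r\big)(\cdot+w_{s,r})\dd r .
\end{equation}
Each $U_r$ is a rearrangement of $\phi$. By Lemma \ref{lem:pair}(b), the integral in \eqref{path} satisfies, for every path $w$, the two bounds claimed for $V_\eps$. Let $V_\eps$ be its expectation.

Write $w=Z+\xi^{[s,s+\eps]}$ as in Lemma \ref{lem:xi}(c). Then $U_{s+\eps}$ is a function of $Z$. So the first term in \eqref{path} has expectation $\Gamma_{\sigma\eps^h}*v_\eps$, where $v_\eps=\E U_{s+\eps}(\cdot+Z_{s,s+\eps})$. If $\eps=\tau$, then $Z=0$ and $v_\tau=\phi$.
\end{proof}

\subsection{The Nash Upper Bound}

\begin{lemma}\label{lem:diss}
Let $H>1/2$ and $\delta>0$. There is $L=L(\delta,M)$ with the following property. If $0\le f\le a$ and $\|f\|_1\le1$, then $\|Qf\|_2\le\delta\sqrt a$ for every local kernel $Q$ of length at least $La^{-1/(Hd)}$.
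\end{lemma}

\begin{proof}
Since $h=H$, scaling preserves the family of local kernels. So we may assume $a=1$. The set $\mathcal C=\{0\le f\le1,\ \|f\|_1\le1\}$ is preserved by local kernels and by translations.

Let $f\in\mathcal C$, let $Q$ have length $1$, and put $\psi=Qf$. Suppose that $\|\psi\|_2>\delta$. Fix $\bar H\in(H,1)$. Lemma \ref{lem:duh} with $\eps=2^{-j/\bar H}$ gives
\[
\|\Delta_j\psi\|_1\le o_j+C2^{-j(1/\bar H-1)},\qquad j\ge0 .
\]
Also $\|\psi-S_J\psi\|_\infty\le C$. Hence $\|\psi-S_J\psi\|_2\le\delta/2$ for some $J=J(\delta,M)$. Thus $\|S_J\psi\|_2\ge\delta/2$, while $\|S_J\psi\|_1\le C$. Nash's inequality
\begin{equation}\label{nashineq}
\|u\|_2^{1+2/d}\le C\|\nabla u\|_2\|u\|_1^{2/d}
\end{equation}
shows that $\|\nabla S_J\psi\|_2\ge c(\delta)$.

Next apply a local kernel $Q'$ of small length $\tau$. Write $Q'\psi=\E U$, where $U$ is the composition of $\psi$ with the flow. Let $N$ be the total increment of the noise, which has density $\Gamma_{\sigma\tau^H}$. By \eqref{path}, Taylor's formula and Bernstein's inequalities,
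\[
\|S_JU-S_J\psi-N\cdot\nabla S_J\psi\|_2\le C_J(|N|^2+M\tau).
\]
Since $\|U\|_2=\|\psi\|_2$ and $S_J$ is a contraction on $L^2$, it follows that
\begin{align*}
\big(\|\psi\|_2^2-\|Q'\psi\|_2^2\big)^{1/2}
&=\big(\E\|U-\E U\|_2^2\big)^{1/2}\ge\big(\E\|S_JU-\E S_JU\|_2^2\big)^{1/2}\\
&\ge\sigma\tau^Hc(\delta)-C_J(\tau^{2H}+M\tau).
\end{align*}
Fix $\tau=\tau(\delta,M)$ so that the right side is a positive number $c_1$. We have shown that either $\|Qf\|_2\le\delta$ or $\|Q'Qf\|_2^2\le\|f\|_2^2-c_1^2$.

A product of $n>c_1^{-2}$ such pairs $Q'Q$ therefore maps $\mathcal C$ into $\{\|f\|_2\le\delta\}$. By \eqref{mix}, the lemma holds with $L=n(1+\tau)$.
\end{proof}

\begin{proposition}\label{prop:nash}
Every local kernel of length $\tau$ satisfies $\|Q\|_{L^1\to L^\infty}\le C\tau^{-hd}$. For $b\in\cB_M$ and every $x$,
\begin{equation}\label{nash}
\PP(\Phi_{0,t}(x)\in\mathrm dy)\le Ct^{-Hd}\dd y .
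\end{equation}
Moreover, \eqref{E1} holds.
\end{proposition}

\begin{proof}
For $H\le1/2$ the local kernels are those of an advection--diffusion equation, and the first assertion is Nash's classical argument \cite{Nash}. The drift cancels in the energy identity, so \eqref{nashineq} gives $\|Q\|_{L^1\to L^2}\le C\tau^{-d/4}$. One then composes this with the same bound for the adjoint.

Let $H>1/2$. Fix $\Lambda$, and consider only drifts in $\cB_M$ with $\|\nabla b\|_\infty\le\Lambda$. This subclass is preserved by translations and time reversal. Let $\mathcal N(\tau)$ be the supremum of $\|Q\|_{L^1\to L^\infty}$ over the corresponding local kernels of length $\tau$.

First suppose that $e^{\Lambda\tau}\le3/2$. Gaussian regression on the total increment $N$ gives $\xi^I_r=l(r)N+\xi'_r$, where $\xi'$ is independent of $N$. We have $0\le l\le1$, because the integrand in the proof of Lemma \ref{lem:xi} is nonnegative and increasing in time. Given $\xi'$, the endpoint of the solution is $x+N+A(N)$. By Gronwall's lemma, $A$ has Lipschitz constant at most $e^{\Lambda\tau}-1\le1/2$. Hence
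\[
\mathcal N(\tau)\le2^d\|\Gamma_{\sigma\tau^H}\|_\infty=C_2\tau^{-Hd},
\]
where $C_2$ does not depend on $\Lambda$.

Take $\delta=2^{-Hd}$ in Lemma \ref{lem:diss}, and put $C_3=\max\{C_2,L^{Hd}\}$. Suppose that $\mathcal N(\tau)\le a:=C_3\tau^{-Hd}$. Then $\tau\ge La^{-1/(Hd)}$. By Lemma \ref{lem:diss}, a product of two kernels of length $\tau$ has norm at most $\delta\sqrt a$ from $L^1$ to $L^2$. By taking adjoints, it has the same bound from $L^2$ to $L^\infty$. Now \eqref{mix} gives
\[
\mathcal N(4\tau)\le\delta^2a=C_3(4\tau)^{-Hd}.
\]
By induction, $\mathcal N(\tau)\le C_3\tau^{-Hd}$ for all $\tau$. Since $C_3$ does not depend on $\Lambda$, the first assertion follows.

Estimate \eqref{nash} for $t=1$ follows from \eqref{mix} for $P^b$. It holds for every $x$ by continuity of the flow, and for every $t$ by scaling. Finally, Lemma \ref{lem:pair}(b) gives
\[
\E|b(t,\Phi_{0,t}(x))|\le Ct^{-Hd/p}=Ct^{H-1},
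\]
which is integrable.
\end{proof}

\subsection{Expansion of Positivity}

We first show that a short local kernel is close to a Gaussian convolution outside a small set.

\begin{lemma}\label{lem:onestep}
Let $Q$ be a local kernel of length $\tau$, and put $\ell=\tau^h$ and $\varpi=\min\{p,d\}>1$. For $|\phi|\le1$ and $\eta>0$,
\[
\big|\{|Q\phi-\Gamma_{\sigma\ell}*\phi|>\eta\}\big|\le C_\eta M^p\ell^{\varpi},
\]
where $C_\eta$ does not depend on $M$.
\end{lemma}

\begin{proof}
Let first $\tau=1$, and put $u=Q\phi-\Gamma_\sigma*\phi$. Lemma \ref{lem:duh} with $\eps=1$ gives $\|S_Ju\|_{L^{p,\infty}}\le C2^JM$. For $j>J$, apply the same lemma with $\eps=2^{-j/\bar H}$, where $h<\bar H<1$. It writes $\Delta_ju$ as the sum of a function bounded by $o_j$ and a function whose $L^{p,\infty}$ norm is at most $CM2^{-j(1/\bar H-1)}$. Here $o_j$ and $C$ do not depend on $M$.

Choose $J$ with $\sum_{j>J}o_j\le\eta/2$. Then $u=u_1+u_2$, where $|u_1|\le\eta/2$ and $\|u_2\|_{L^{p,\infty}}\le C_\eta M$. This proves the case $\tau=1$.

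In general, rescale time by $\tau$ and space by $\ell$. This replaces $M$ by $M\tau^{1-h}\ell^{-d/p}$, so the exceptional set has measure at most $C_\eta M^p\ell^{p(1-h)/h}$. The exponent $p(1-h)/h$ equals $p\le d$ if $H\le1/2$, and it equals $d<p$ if $H>1/2$.
\end{proof}

Because $\varpi>1$, the exceptional set is much smaller than a layer of thickness $\ell$ around an interface. It therefore cannot stop positivity from spreading.

\begin{lemma}\label{lem:spread}
Let $D$ be a cube and let $0<\vartheta<1/4$. There are $N\in\mathbb N$ and $\tau,\delta>0$, with $N\tau\le1/3$, such that the following holds. If $E\subset D$, $|E|\ge2\vartheta|D|$, and $Q_1,\dots,Q_N$ are local kernels of length $\tau$, then
\[
\big|\{x\in D:Q_N\cdots Q_1\one_E(x)\ge\delta\}\big|\ge(1-3\vartheta)|D| .
\]
\end{lemma}

\begin{proof}
Divide $D$ into $n^d$ equal cells of side $\ell$, and put $\tau=\ell^{1/h}$. There is $\eta>0$, independent of $n$, with the following property. If a set $E'$ fills a fraction at least $\vartheta$ of a cell, then $\Gamma_{\sigma\ell}*\one_{E'}\ge2\eta$ on that cell and on its neighbors.

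Put $E_0=E$ and $E_{k+1}=\{Q_{k+1}\one_{E_k}\ge\eta\}$. Then $Q_k\cdots Q_1\one_E\ge\eta^k\one_{E_k}$. Let $\mathcal A_0$ be the set of cells of which $E_0$ fills a fraction at least $\vartheta$. For $k\ge1$, let $\mathcal A_k$ be the set of cells of which $E_k$ fills a fraction at least $1-\vartheta$. Put $v_k=n^{-d}\#\mathcal A_k$. The assumption on $E$ gives $v_0\ge\vartheta$.

Consider a cell which belongs to $\mathcal A_k$ or neighbors it, but does not belong to $\mathcal A_{k+1}$. A fraction at least $\vartheta$ of this cell lies in the exceptional set of Lemma \ref{lem:onestep} for $\phi=\one_{E_k}$. So there are at most $C'n^{d-\varpi}$ such cells, with $C'$ independent of $n$ and $k$. Lemma \ref{lem:iso} yields
\[
v_{k+1}\ge v_k+\frac{v_k(1-v_k)}{2dn}-C'n^{-\varpi}.
\]

Put $e=\vartheta(1-\vartheta)/(4dn)$ and $N=\lceil1/e\rceil$. For large $n$ we have $C'n^{-\varpi}\le e$ and $N\tau\le1/3$, since $\varpi>1$ and $1/h>1$. Then $v_{k+1}\ge v_k+e$ if $\vartheta\le v_k\le1-\vartheta$, and $v_{k+1}\ge1-2\vartheta$ if $v_k>1-\vartheta$. By induction,
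\[
v_k\ge\min\{\vartheta+ke,\ 1-2\vartheta\}.
\]
Thus $|E_N\cap D|\ge(1-2\vartheta)(1-\vartheta)|D|$, and we take $\delta=\eta^N$.
\end{proof}

\begin{proposition}\label{prop:lower}
For every $R$ there is $c_R>0$ such that, for all $b\in\cB_M$ and all $x$,
\[
P^b(x,\mathrm dy)\ge c_R\one_{\{|x-y|\le R\}}\dd y .
\]
In particular, \eqref{E2} holds.
\end{proposition}

\begin{proof}
We may take $x=0$. Let $\phi$ be a bounded probability density supported in $\Ball_R$. Divide $[0,1]$ into $[0,1/3]$, then $N$ intervals of length $\tau$, and finally $[t,1]$, where $t=1/3+N\tau\le2/3$. The values of $N$ and $\tau$ will be chosen below. Number the short intervals from right to left. Then \eqref{mix} reads
\[
P^b\phi(0)=\E\int f_0\;Q_N\cdots Q_1f_1 .
\]
Here $f_0$ is the conditional density of $\Phi_{0,1/3}(0)-Z_{1/3}$ given $Z$. Likewise, $f_1$ is the conditional density of $\Phi_{t,1}^{-1}(\zeta)-Z_t$, where $\zeta$ is an independent variable with density $\phi$.

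By Proposition \ref{prop:nash}, $f_0,f_1\le C_4$. We have $\E|Z_r|^2\le\E|B_r|^2$, and \eqref{E1} holds for both $b$ and $\check b$. Hence
\[
\E\int|y|\,(f_0+f_1)(y)\dd y\le R+C_5 .
\]
The constants $C_4$ and $C_5$ do not depend on $N$ or $\tau$. Let $D$ be the centered cube of side $8(R+C_5)$. By Markov's inequality, with probability at least $1/2$ both $f_0$ and $f_1$ give $D$ mass at least $1/2$.

On this event, the set $E=D\cap\{f_1\ge1/(4|D|)\}$ has measure at least $1/(4C_4)$. Choose $N,\tau,\delta$ by Lemma \ref{lem:spread} with $\vartheta=1/(12C_4|D|)$. Then $Q_N\cdots Q_1f_1\ge\delta/(4|D|)$ on $D$, except on a set of measure at most $1/(4C_4)$. That set has $f_0$-mass at most $1/4$. Hence $P^b\phi(0)\ge\delta/(32|D|)$.

Finally, if $|x-y|\le R$, then $P^b(x,\cdot)$ and $P^b(y,\cdot)$ both dominate $c_{R+1}$ times Lebesgue measure on $x+\Ball_1$. This gives \eqref{E2}.
\end{proof}

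\section{Proof of the Main Results}\label{sec6}

Estimates \eqref{E1} and \eqref{E2} now hold in both cases, so all the results of Section \ref{sec3} apply.

\subsection{Proof of Theorem \ref{thm1}}

\noindent\emph{Step 1: existence.}
Let $b_n$, $x_n$ and $X^n$ be as in (iii). Such drifts exist: mollify $b\one_{\{\beta\le n\}}$ in space. By Lemma \ref{lem:mom} and Kolmogorov's criterion, the laws of $(X^n,B,W)$ are tight. Along a convergent subsequence, realize these triples so that they converge almost surely to a limit $(X,B,W)$. The increments of $W$ after time $s$ are independent of $(X,W)|_{[0,s]}$, and the joint law of $(B,W)$ is unchanged. So $B$ is an fBm in the required sense for the augmented filtration of $(X,W)$.

The marginal laws of $X^n$ satisfy \eqref{kry2} under (H2) and \eqref{nash} under (H3). By Fatou's lemma and weak convergence, so do those of $X$. We have
\begin{multline*}
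\E\int_0^1|b_n(t,X^n_t)-b(t,X_t)|\dd t\le\E\int_0^1|b_n-b_m|(t,X^n_t)\dd t\\
+\E\int_0^1|b_m(t,X^n_t)-b_m(t,X_t)|\dd t+\E\int_0^1|b_m-b|(t,X_t)\dd t .
\end{multline*}
The first and third terms tend to zero as $n,m\to\infty$, by Lemma \ref{lem:conv}. The second tends to zero as $n\to\infty$ for fixed $m$. Thus every limit point is a weak solution.

Under (H3), the density bound and the local integrability of $|b|^{1/(1-H)}$ give
\[
\E\int_s^1|b(t,X_t)|^{\frac1{1-H}}\one_{\{|X_t|\le R\}}\dd t<\infty\qquad\text{for all }s,R>0 .
\]
This implies \eqref{class}, and (i) is proved.

\medskip\noindent\emph{Step 2: uniqueness under {\rm(H2)}.}
The noise $B=X-x-\int_0^\cdot b(t,X_t)\dd t$ is a Borel function of $X$. In both cases it therefore suffices to identify the law of $X$.

Let $X^1$ and $X^2$ be weak solutions starting from $x$. Take $\eta$ from Proposition \ref{prop:grad}(ii), and choose $\gamma\in(1,1/(1-H))$ with $1-1/\gamma>H-\eta$. For $K\in\mathbb N$ put $\tau=K^{-q}$. Since $|\{\beta>K\}|\le M^q\tau$, estimate \eqref{kry1} gives
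\[
\E\int_0^1|b(r,X^i_r)|\one_{\{\beta(r)>K\}}\dd r\le C\tau^{1-1/\gamma},\qquad i=1,2 .
\]
By Lemma \ref{lem:conv}, a sufficiently fine spatial mollification $g_K$ of $b\one_{\{\beta\le K\}}$ therefore satisfies
\[
\int_0^1e_K(r)\dd r\le C\tau^{1-1/\gamma},\qquad e_K(r):=\sum_{i=1,2}\E|b-g_K|(r,X^i_r).
\]
We have $g_K\in\cB_M$, and $\omega_K(u)=C\tau^{\eta-H}u^{-H}$ is a gradient bound for $g_K$. Moreover,
\[
\int_0^1\int_0^t\omega_K(t-r)e_K(r)\dd r\dd t\le C\tau^{\eta-H+1-1/\gamma}\longrightarrow0\qquad(K\to\infty).
\]
Along a subsequence, the inner integral tends to zero for all $t$ in a set $\mathbb T$ of full measure.

Let $F$ be a test functional with times in $\mathbb T$. Apply Lemma \ref{lem:comp} with $s=0$ and $g=g_K$. Then $\E\mathcal D(X^i)\to0$, so
\[
\E F(X^1)=\lim_K\E F(\Phi^{g_K}_{0,\cdot}(x))=\E F(X^2).
\]
Since the paths are continuous, $X^1$ and $X^2$ have the same law.

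\medskip\noindent\emph{Step 3: uniqueness under {\rm(H3)}.}
Let $X$ be a weak solution satisfying \eqref{class}. Fix drifts $b_n$ as in (iii), and put $X^n=\Phi^{b_n}_{0,\cdot}(x)$ on the probability space of $X$. We will show that $\E F(X)=\lim_n\E F(X^n)$ for all test functionals with times in a set of full measure. The law of $X^n$ does not depend on the chosen solution, so this proves uniqueness.

We first claim that, for almost every $s$,
\begin{equation}\label{ac}
\Law(X_s,\Theta_s)\ll\mathrm dy\otimes\Law(\Theta_s).
\end{equation}
Indeed, stop the drift part of $X$ when its variation reaches $m$. The corresponding function $\alpha$ in Lemma \ref{lem:freeze} is integrable, so $\alpha^*(s)<\infty$ for almost every $s$. For such $s$, estimate \eqref{freeze2} gives $\sum_j\E\|\Delta_j\mu_s^\Theta\|_1<\infty$. Thus \eqref{ac} holds for the process with stopped drift. Letting $m\to\infty$ proves the claim.

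By Fubini's theorem, the set $\mathbb T$ of times $t$ with $\int_0^t(t-r)^{-H}|b(r,X_r)|\dd r<\infty$ a.s.\ has full measure. Fix a test functional $F$ with times in $\mathbb T$. Fix $s\in(0,t_1)$ satisfying \eqref{ac}, and let $\pi$ be the density in \eqref{ac}. Put $Y^n=\Phi^{b_n}_{s,\cdot}(X_s)$. We show that
\begin{equation}\label{restart}
\E F(X)=\lim_n\E F(Y^n).
\end{equation}

Let $\eps>0$. By Lemma \ref{lem:mom}, we can choose $L$ and $R$ such that
\[
\PP(\pi(X_s,\Theta_s)>L)+\sup_n\PP\big(\sup_r|Y^n_r|>R\big)\le\eps .
\]
Apply Proposition \ref{prop:grad}(i) with the exponents $(\infty,1/(1-H))$ in place of $(p,q)$. It shows that
\[
\omega_K(u)=C_0\big(K^{H/(1-H)}+u^{-H}\big)
\]
is a gradient bound for every regular drift bounded by $K$. Put $w_K(r)=\sum_j\omega_K(t_j-r)\one_{\{r<t_j\}}$.

On $\{|b|>K\}$ we have $K^{H/(1-H)}|b|\le|b|^{1/(1-H)}$. Hence \eqref{class}, (H3), the definition of $\mathbb T$ and dominated convergence give
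\[
\int_s^1w_K(r)\Big(\big(|b|\one_{\{|b|>K\}}\big)(r,X_r)+\int_{\Ball_R}\big(|b|\one_{\{|b|>K\}}\big)(r,y)\dd y\Big)\dd r\longrightarrow0\quad\text{a.s.}
\]
as $K\to\infty$. For fixed $K$, the spatial mollifications of $b\one_{\{|b|\le K\}}$ converge boundedly and almost everywhere. By \eqref{ac}, $X_r$ has a density for almost every $r$, so they also converge along $X$. We can therefore choose $K$, and then a regular drift $g$ with $|g|\le K$, such that
\[
\PP(\mathcal D(X)\ge\eps)\le\eps,\qquad\int_s^1w_K(r)\int_{\Ball_R}|b-g|(r,y)\dd y\dd r\le\frac{\eps^2}L .
\]
Here $\mathcal D$ is the quantity in Lemma \ref{lem:comp} for $g$ and $\omega_K$.

The map $\Phi^{b_n}_{s,r}$ preserves volume and is a function of $\Theta_s$. By \eqref{ac} and Markov's inequality,
\[
\PP(\mathcal D(Y^n)\ge\eps)\le\eps+\frac L\eps\int_s^1w_K(r)\int_{\Ball_R}|b_n-g|(r,y)\dd y\dd r .
\]
The functions $r\mapsto\int_{\Ball_R}|b_n-b|(r,y)\dd y$ are uniformly bounded and tend to zero in measure, and $w_K$ is integrable. So the upper limit of the right side is at most $2\eps$. Lemma \ref{lem:comp} compares both $X$ and $Y^n$ with $\Phi^g_{s,\cdot}(X_s)$, and it gives $\limsup_n|\E F(X)-\E F(Y^n)|\le8\eps$. This proves \eqref{restart}.

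Finally, Proposition \ref{prop:holder} for $b_n$ on $[s,t_1]$ gives
\[
|\E F(Y^n)-\E F(X^n)|\le\E\min\Big\{2,\ C\Big(\frac{|X_s-X^n_s|}{(t_1-s)^H}\Big)^\theta\Big\}.
\]
As $s\downarrow0$, we have $X_s\to x$ a.s.\ and $\E|X^n_s-x|\le Cs^H$. So the right side tends to zero uniformly in $n$. Together with \eqref{restart}, this gives $\E F(X)=\lim_n\E F(X^n)$, and (ii) is proved.

\medskip\noindent\emph{Step 4: conclusion.}
Part (iii) follows from Step 1 and (ii). For a regular drift, the path of the solution on $[t,1]$ is a function of $\Phi_{0,t}(x)$ and $\Theta_t$, so (iv) is Proposition \ref{prop:holder}. The general case follows from (iii), because $\TV$ is lower semicontinuous under weak convergence. \qed

\subsection{Proof of Theorem \ref{thm2}}

By scaling we may take $t=1$. By Theorem \ref{thm1}(iii) and the Arzel\`a--Ascoli theorem, we may assume that $b\in\cB_M$. Proposition \ref{prop:nash} shows that $P^b$ has a bounded density.

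Repeat the proof of Proposition \ref{prop:holder} on $[0,1/2]$, and add $[1/2,1]$ to the family of intervals. The hypothesis of Lemma \ref{lem:split} still holds, with $s=0$. Given $Z$, the kernel over $[1/2,1]$ maps $\phi$ to a function bounded by $C\|\phi\|_1$, by \eqref{block} and \eqref{nash}. Hence
\[
|P^b\phi(x)-P^b\phi(x')|\le C\|\phi\|_1|x-x'|^\theta .
\]
The same holds for the adjoint $P^{\check b}$. So the density has a version $\rho_1$ which is $\theta$-H\"older in both variables. The lower bound is Proposition \ref{prop:lower}.

For the upper bound we may assume $|x-y|\ge4$. Let $\phi$ be a bounded probability density supported in $y+\Ball_1$, and let $\zeta$ be an independent variable with this density. Split along $[0,1/2]$ and $[1/2,1]$. Then $P^b\phi(x)=\E\int f_0f_1$, where $f_0,f_1\le C$ are the conditional densities of $\Phi_{0,1/2}(x)$ and $\Phi_{1/2,1}^{-1}(\zeta)$. Every point is at distance at least $|x-y|/2$ from $x$ or from $y$. Therefore
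\[
P^b\phi(x)\le C\,\PP\big(|\Phi_{0,1/2}(x)-x|\ge\tfrac12|x-y|\big)+C\,\PP\big(|\Phi_{1/2,1}^{-1}(\zeta)-\zeta|\ge\tfrac14|x-y|\big).
\]
Apply Lemma \ref{lem:mom} to $b$ and to $\check b$, and let $\phi$ concentrate at $y$. \qed

\appendix

\section{Technical Lemmas}\label{appA}

\begin{lemma}\label{lem:pair}
Let $f\ge0$ be a Borel function on $\R^d$.
\begin{enumerate}
\item[\rm(a)] Let $\kappa>0$, and let $\mu$ be a probability measure with $k:=\sup_j2^{j(d/p+\kappa)}\|\Delta_j\mu\|_1<\infty$. Then $\mu$ has a density. If $f\in\M^p$, then
\[
\int f\dd\mu\le Ck\|f\|_{\M^p},\qquad\int f\dd\mu\le\int S_Jf\dd\mu+C2^{-\kappa J}k\|f\|_{\M^p}.
\]
\item[\rm(b)] If $1<p<\infty$ and $u\in L^1\cap L^\infty$, then $\int f|u|\le\|f\|_{L^{p,\infty}}\|u\|_\infty^{1/p}\|u\|_1^{1/p'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The series $\sum_j\Delta_j\mu$ converges in $L^1$. We have $\Delta_j\mu=\chi_j*\Delta_j\mu$, where $\chi_j=2^{jd}\chi(2^j\cdot)$ for a fixed even Schwartz function $\chi$. Covering $\R^d$ by balls of radius $2^{-j}$ gives $\||\chi_j|*f\|_\infty\le C2^{jd/p}\|f\|_{\M^p}$. So $\int f|\Delta_j\mu|\le C2^{-\kappa j}k\|f\|_{\M^p}$, and we sum over $j$.

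(b) By the layer-cake formula,
\[
\int f|u|\le\|f\|_{L^{p,\infty}}\int_0^{\|u\|_\infty}|\{|u|>l\}|^{1/p'}\dd l .
\]
Now apply H\"older's inequality.
\end{proof}

\begin{lemma}\label{lem:conv}
Let $(\mu^n_t)$ be measurable families of probability measures with uniformly bounded first moments. Suppose that, uniformly in $n$, they satisfy \eqref{kry2} in case {\rm(H2)}, or $\mu^n_t(\mathrm dy)\le Ct^{-Hd}\dd y$ in case {\rm(H3)}. Let $f_n\ge0$ be bounded in the corresponding mixed norm $\|\cdot\|$, and let $f_n\to0$ in $L^1_{\rm loc}([0,1]\times\R^d)$. Then
\[
\int_0^1\int f_n(t,y)\,\mu^n_t(\mathrm dy)\dd t\to0 .
\]
\end{lemma}

\begin{proof}
We have $\mu^n_t(\Ball_R^c)\le C/R$. Put $\delta_{n,R}=\int_0^1\int_{\Ball_{2R}}f_n$, which tends to zero for fixed $R\ge1$.

Consider case (H2). For $f\ge0$ we have $|S_Jf|\le C_J\|f\|_{\M^p}$ everywhere. By the rapid decay of the kernel of $S_J$, we also have $|S_Jf|\le C_J\int_{\Ball_{2R}}f+C_JR^{-1}\|f\|_{\M^p}$ on $\Ball_R$. Lemma \ref{lem:pair}(a) and H\"older's inequality in time bound the integral by
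\[
C2^{-\kappa J}+C_JR^{-1}+C_J\delta_{n,R}.
\]
Let $n$, $R$ and $J$ tend to infinity in this order.

In case (H3), apply Lemma \ref{lem:pair}(b) on $[0,s]\times\R^d$ and on $[s,1]\times\Ball_R^c$. This bounds the integral by $Cs^H+CR^{-1/p'}+Cs^{-Hd}\delta_{n,R}$. Let $n\to\infty$, and then let $R\to\infty$ and $s\to0$.
\end{proof}

\begin{lemma}\label{lem:iso}
A subset of $\{1,\dots,n\}^d$ with $vn^d$ points has at least $v(1-v)n^{d-1}/(2d)$ neighbors in its complement.
\end{lemma}

\begin{proof}
Join each point of the subset to each point of the complement by changing the coordinates one after another. Each of these $v(1-v)n^{2d}$ paths crosses a boundary edge. Each edge lies on at most $n^{d+1}$ paths, and each point meets at most $2d$ edges.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{appB}

\noindent\emph{Part (i).}
Choose $a\in(0,H)$ with $1/q+ad/p>1-a$. Let $\psi\in C_c^\infty(\R^d)$ equal $\pm ay_2$ near $\pm e_1$, and put $V=(\partial_2\psi,-\partial_1\psi,0,\dots,0)$. The drift $b(t,y)=t^{a-1}V(y/t^a)$ is divergence-free. Its spatial norm $\|b(t,\cdot)\|_p=Ct^{a-1+ad/p}$ belongs to $L^q(0,1)$.

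Since $t^{-a}B_t\to0$ a.s.\ as $t\downarrow0$, each of the processes $\pm t^ae_1+B_t$ solves \eqref{sde} up to a positive stopping time. After that time the drift is regular, so they extend to solutions $X^\pm$ satisfying \eqref{class}. Their laws are mutually singular, because $t^{-a}X^\pm_t\to\pm e_1$.

\medskip\noindent\emph{Part (ii).}
We apply one random sinusoidal shear at each dyadic time. Such shears are a standard model of chaotic mixing \cite{Pie}.

Let $(e,e')$ be a uniformly distributed orthonormal pair, and let $\varphi$ be an independent uniform phase. For $\Lambda\ge1$ put
\[
v(y)=\Lambda e\sin(e'\cdot y+\varphi),\qquad\mathsf A(y)=-\Lambda\cos(e'\cdot y+\varphi)\,(e\otimes e'-e'\otimes e).
\]
Then $v=\dv\mathsf A$. The time-one map of $v$ is $\Psi(y)=y+v(y)$. For a unit vector $u$,
\[
|\nabla\Psi(y)u|\ge|e\cdot u+\Lambda(e'\cdot u)\cos(e'\cdot y+\varphi)| .
\]
Jensen's formula gives $\E\log|a_1+a_2\cos\varphi|\ge\log(|a_2|/2)$ for real $a_1,a_2$. Hence, for all $y$ and $u$,
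\begin{equation}\label{lyap}
\E\log|\nabla\Psi(y)u|\ge\log\Lambda-C_d .
\end{equation}
Fix $\Lambda$ so that the right side is at least $2+\log4$.

Let $V=\dv(\chi(\cdot/R)\mathsf A)$, where $\chi\in C_c^\infty$ equals $1$ on $\Ball_1$ and $R\ge1$. This field is divergence-free and compactly supported, and it equals $v$ on $\Ball_R$. Its $C^2$ norm is at most $C\Lambda$. Take independent copies $V_k$ of $V$, independent of $B$. With $s_k=2^{-k}$ and $\eta\in(0,1)$, define
\[
b(t,y)=\sum_{k\ge1}\eta^{-1}s_k^{H-1}\one_{[s_k,(1+\eta)s_k)}(t)\,V_k(y/s_k^H).
\]
Every realization of $b$ satisfies the bound in the statement, and hence (H2) with $p=\infty$. Suppose that every realization admits a strong solution. We derive a contradiction for suitable $R$ and $\eta$.

Let $X^n$ and $\hat X^n$ solve the equation with drift $b\one_{\{t\ge s_n\}}$, starting from $0$ and from $s_n^He_1$. For fixed $b$, Theorem \ref{thm1} shows that $(X^n,B)$ and $(\hat X^n,B)$ both converge in law to $(S(B),B)$, where $S(B)$ is the strong solution. Every limit point of $(X^n,\hat X^n,B)$ therefore has equal first and second components. Thus $\hat X^n_1-X^n_1\to0$ in probability. By dominated convergence, this also holds after averaging over $b$.

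From now on we average over both $b$ and $B$. For $0\le k\le n$ put
\[
Y_k=s_{n-k}^{-H}X^n_{s_{n-k}},\qquad D_k=s_{n-k}^{-H}\big(\hat X^n_{s_{n-k}}-X^n_{s_{n-k}}\big).
\]
By self-similarity, the law of $(Y_k,D_k)$ does not depend on $n\ge k$. Hence $D_k\to0$ in probability. In these rescaled variables, each step moves points by at most $C\Lambda$, adds a common noise increment, and multiplies by $2^{-H}$. Together with Gronwall's lemma, this gives
\begin{equation}\label{apriori}
\E|Y_k|\le C\Lambda,\qquad|D_k|\le C\Lambda,\qquad\big|\log(|D_{k+1}|/|D_k|)\big|\le C\Lambda ,
\end{equation}
with $C$ independent of $R$ and $\eta$.

Up to translations and the factor $2^{-H}$, one step is the time-one map of $\dot y=V(y+z_r)$. Here $z$ is the rescaled noise increment while the shear acts, so it has the law of $\eta^HB$. The field $V$ is independent of $(Y_k,D_k)$. Consider the event
\[
\Omega_k=\big\{|Y_k|\le R-C\Lambda,\ \|z\|_\infty\le\eps,\ |D_k|\le\eps\big\}.
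\]
We have $(1+\Lambda)^{-1}\le|\nabla\Psi(y)u|\le1+\Lambda$ for unit vectors $u$. So the $C^2$ bound on $V$ shows that, for small $\eps=\eps(\Lambda)$,
\[
|D_{k+1}|\ge\tfrac14|\nabla\Psi(Y_k)D_k|\qquad\text{on }\Omega_k .
\]
By \eqref{lyap} and \eqref{apriori},
\[
\E\log|D_{k+1}|-\E\log|D_k|\ge2-C\Lambda\,\PP(\Omega_k^c).
\]
Choose $R$ large and $\eta$ small, depending only on $H,d,\Lambda$. Since $D_k\to0$ in probability, the right side is then at least $1$ for all large $k$. So $\E\log|D_k|\to\infty$, which contradicts $|D_k|\le C\Lambda$. \qed

\end{document}
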